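# A Worm Domain with Compact $\bar\partial$-Neumann Operator and No Stein Neighborhood Basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth bounded pseudoconvex domain in $\mathbb C^2$ whose $\bar\partial$-Neumann operator is compact, although every function holomorphic near its closure extends to a fixed larger open set. In particular, the closure has no Stein neighborhood basis. To prove compactness, we treat each dyadic band of frequencies as a degenerate electronic level in a Born–Oppenheimer problem, and we make its holonomy non-commutative. The extension is forced by a family of pseudoconcave barriers. We also show that Mergelyan approximation fails on the domain, that its Diederich–Fornæss index is at most $2/3$, and that examples exist in every higher dimension.

## 1. Introduction and Background

In 1977, Diederich and Fornæss [9] found a smooth bounded pseudoconvex domain in $\mathbb C^2$ whose closure cannot be approximated from outside by pseudoconvex open sets. One says that the closure has no *Stein neighborhood basis*. Barrett [1] and Christ [6] later showed that the $\bar\partial$-Neumann operator is irregular on these *worm domains*. In the other direction, Kohn and Nirenberg [15] proved that a compact $\bar\partial$-Neumann operator preserves every Sobolev space $W^s$, $s\ge0$.

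This paper concerns the relation between compactness and Stein neighborhoods. The standard sufficient condition for compactness is Catlin's property (P) [5], and Sibony [18] proved that (P) also yields a Stein neighborhood basis. In his 2006 ICM survey, Straube [19, §2.1] raised the question of what compactness itself implies about such bases. We show in Theorem 2.1 that compactness does not imply their existence, in any dimension $n\ge2$.

The implication does hold for locally convexifiable domains [11] and for smooth Hartogs domains in $\mathbb C^2$ [7], since compactness is equivalent to (P) in both classes. Recently, Wang, Yuan and Zhang [21] found a smooth bounded pseudoconvex complete Reinhardt domain in $\mathbb C^3$ with compact $\bar\partial$-Neumann operator and an analytic disc in its boundary. The dilates of such a domain form a Stein neighborhood basis, so their example does not decide the question. To our knowledge, no counterexample was known in any dimension.

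Our method has a parallel in Herman's analysis of the Renner–Teller effect [14]. There a degenerate electronic level has no smooth eigenbasis. Herman keeps the whole level as a block, writes it in a smooth basis that does not diagonalize it, and retains the off-diagonal terms. He then proves that the resulting matrix Hamiltonian has discrete spectrum by comparison with scalar operators. A similar block structure appears on the boundary of a worm. The variable $z$ along the annulus is the nuclear coordinate, a real variable $x$ transverse to it is the electronic coordinate, and a dyadic band of frequencies in $x$ is the level. On a Hartogs domain the frequency is conserved, and the block splits into scalar magnetic operators. We arrange that it does not split, and the off-diagonal coupling produces compactness. No theorem of [14] is needed.

Several other ingredients have precedents. Holes of small capacity, and lower bounds obtained from holonomy around them, appear in the abelian setting in Christ and Fu [7]. The link between winding and Stein neighborhoods goes back to [9] and to Bedford and Fornæss [2]. Lemma 3.2 uses a device of Bell [3], and Lemma 4.4 is a case of Derridj's maximal estimates [8]. Inequality (5.3) is of the type used by Liu [16]. We prove all of these steps in the form we need.

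## 2. Description of the Model and Statement of the Main Theorem

For a real function $\varphi$, write $\partial\varphi(V)=\sum\varphi_{z_j}V_j$ and $\mathcal H\varphi(V)=\sum\varphi_{z_j\bar z_k}V_j\bar V_k$. We identify a $(0,1)$-form with its vector of coefficients.

Let $\Omega\subset\mathbb C^n$ be a smooth bounded pseudoconvex domain with defining function $\rho$. Let $\mathcal D$ be the space of $(0,1)$-forms $u$ that are smooth on $\overline\Omega$ and satisfy $\partial\rho(u)=0$ on $b\Omega$. Put $Q(u)=\|\bar\partial u\|^2+\|\bar\partial^*u\|^2$. The $\bar\partial$-Neumann operator $N_q$ is the inverse of $\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ on $(0,q)$-forms. The *Diederich–Fornæss index* is the supremum of those $\eta\in(0,1)$ for which some smooth defining function makes $-(-\rho)^\eta$ plurisubharmonic in $\Omega$.

Our model lives in $\mathbb C^2$, with coordinates $(z,w)$. Set
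$$\sigma=\log|z|,\qquad \mathcal A=\{|\sigma|<13\},\qquad \mathcal A_0=\{|\sigma|\le6\}.$$
Given smooth real functions $\theta$ and $b$ on $\overline{\mathcal A}$, define real coordinates $x,y$ and functions $r,S$ by
$$x+i\big(y+b(z)\big)=e^{-i\theta(z)}w,\qquad r=-y,\qquad S=\frac{\sigma^2}{36}+|w|^2. \tag{2.1}$$
For a smooth convex function $\chi$ that vanishes on $(-\infty,1]$, let
$$\rho=r+\chi(S),\qquad \Omega=\{S<4,\ \rho<0\}. \tag{2.2}$$
If $\theta=\sigma$ and $b=0$, this is a worm whose boundary is Levi-flat where $S<1$. We shall perturb $\theta$ and $b$ so that the Levi form becomes positive over a countable family of small discs in the $z$-plane.

**Theorem 2.1.** *For every $n\ge2$ there is a bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ with $C^\infty$ boundary that has the following properties.*

1. *$N_q$ is compact for $1\le q\le n$.*
2. *Some point outside $\overline\Omega$ belongs to every pseudoconvex open set containing $\overline\Omega$. In particular, $\overline\Omega$ has no Stein neighborhood basis.*
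3. *Some function that is holomorphic in $\Omega$ and smooth on $\overline\Omega$ is not a uniform limit on $\overline\Omega$ of functions holomorphic near $\overline\Omega$.*
4. *The Diederich–Fornæss index of $\Omega$ is at most $2/3$.*

*For $n=2$, the domain has the form (2.2). There is then a ball $V$, centered at a boundary point, such that $F|_\Omega$ extends holomorphically to $\Omega\cup V$ whenever $F$ is holomorphic near $\overline\Omega$.*

Remarks:

1. The case $n=2$ is the hard one. There compactness excludes analytic discs from the boundary [12, Proposition 9], so the usual argument with the annulus of the worm is unavailable.
2. The domain in $\mathbb C^2$ can be taken arbitrarily $C^\infty$-close to the worm with $\theta=\sigma$ and $b=0$.
3. By [15], these domains are exactly regular in all Sobolev spaces. So exact regularity does not imply a Stein neighborhood basis either.

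We use the following published results about smooth bounded pseudoconvex domains. The first three can be found in [20, Chapters 2–4].

**(F1)** For $u\in\mathcal D$,
$$Q(u)=\sum_{j,k}\|\partial u_j/\partial\bar z_k\|^2+\int_{b\Omega}\mathcal H\rho(u)\,\frac{dA}{|\nabla\rho|}.$$

**(F2)** If $\varphi\in C^2(\overline\Omega)$ and $\varphi\le0$, then $\int_\Omega e^\varphi\,\mathcal H\varphi(u)\le Q(u)$ for $u\in\mathcal D$. In particular, $\|u\|^2\le CQ(u)$.

**(F3)** $N_1$ is compact if and only if the unit ball of $Q$ in $\mathcal D$ is precompact in $L^2$. In that case every $N_q$, $q\geq1$, is compact. Near interior points and strictly pseudoconvex boundary points, $Q$ controls the $W^{1/2}$ norm.

**(F4)** The Diederich–Fornæss index is positive [10].

**(F5)** Some function holomorphic in $\Omega$ and smooth on $\overline\Omega$ extends holomorphically across no boundary point [4, 13].

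We also use the classical extension theorem of E. E. Levi and Kneser; see [17, Chapter II].

**(F6)** Suppose $\{\tilde r=0\}$ is a smooth hypersurface and $\mathcal H\tilde r$ is negative on some complex tangent vector at $P$. Then every function holomorphic on the side $\tilde r<0$ near $P$ extends holomorphically to a neighborhood of $P$.

Call $\mu$ a *defect measure* if it is a weak$^*$ limit on $\overline\Omega$ of measures $|u_m|^2dV$, where $u_m\in\mathcal D$, $Q(u_m)\le1$, and $u_m\to0$ weakly in $L^2$. By (F3), every defect measure is carried by the weakly pseudoconvex boundary points, and $N_1$ is compact if all defect measures vanish.

Section 3 constructs the domain in $\mathbb C^2$. Section 4 studies the effective Hamiltonian and proves compactness. Section 5 builds the barriers, and Section 6 treats higher dimensions. The main theorem is assembled in Section 7.

## 3. The Construction of the Domain

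### 3.1 The Matrix Elements of the Levi Form

Write $z=s_1+is_2$. Differentiating (2.1) gives
$$r_w=\tfrac i2e^{-i\theta},\qquad r_z=b_z+\theta_zx,\qquad r_{w\bar w}=0,\qquad r_{z\bar w}=i\theta_z\overline{r_w},$$
$$r_{z\bar z}=b_{z\bar z}+\theta_{z\bar z}\,x+|\theta_z|^2(b+y).$$
Let $L=\partial_z+c\,\partial_w$ with $c=-r_z/r_w$, so that $Lr=0$. In the smooth frame $L,\partial_w$ we obtain
$$\mathcal Hr(V_1L+V_2\partial_w)=(\ell+|\theta_z|^2y)\,|V_1|^2+2\operatorname{Re}\big(i\theta_zV_1\overline{r_wV_2}\big), \tag{3.1}$$
where
$$4\ell=fx+g,\qquad f=\Delta\theta,\qquad g=P_\theta b:=\Delta b-2\alpha\cdot\nabla b+|\alpha|^2b. \tag{3.2}$$
Here and below, with $\partial_j=\partial/\partial s_j$,
$$\alpha=(\partial_2\theta,\,-\partial_1\theta),\qquad \beta=(\partial_2b+b\,\partial_1\theta,\ -\partial_1b+b\,\partial_2\theta).$$
Note that $2i\theta_z=\alpha_1-i\alpha_2$ and $\operatorname{div}\alpha=0$.

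In the coordinates $(s_1,s_2,x,y)$ the volume form is $ds_1\,ds_2\,dx\,dy$. In these coordinates, put $X_j=\partial_j+(\alpha_jx+\beta_j)\partial_x$. Then
$$L=\tfrac12(X_1-iX_2)+y\theta_z\partial_x,\qquad \partial_x+i\partial_y=2e^{-i\theta}\partial_{\bar w},\qquad [X_1,X_2]=-(fx+g)\partial_x. \tag{3.3}$$
For real $\gamma$, define
$$\Lambda_\gamma=\sum_{j=1}^2(X_j+\gamma\alpha_j)^2=\Lambda_0+2\gamma\sum_j\alpha_jX_j+\gamma^2|\alpha|^2 .$$
Since $X_j^*=-X_j-\alpha_j$, the formal adjoint of $\Lambda_\gamma$ is $\Lambda_{1-\gamma}$. We shall see that $\Lambda_{1/2}$ governs compactness, $\Lambda_{-1}$ governs holomorphic extension, and $\Lambda_2$ governs the exponent $2/3$.

For any smooth $\varphi$ we have $L\bar L\varphi=\mathcal H\varphi(L)+(L\bar c)\varphi_{\bar w}$. Taking $\varphi=r$ determines $L\bar c$, and hence
$$\mathcal H\varphi(L)=L\bar L\varphi+\mathcal Hr(L)\,\varphi_{\bar w}/r_{\bar w}. \tag{3.4}$$
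In particular, $\mathcal H\varphi(L)=\frac14\Lambda_0\varphi$ wherever $y=\ell=0$.

### 3.2 The Holes

Let $a_0$ be a large integer. Let $A$ consist of the integers $a\ge a_0$ that lie in one of the sets
$$\{4^i+q:\ 0\le q<2^i\}\ \cup\ \{2^ip:\ 2^i\le p<7\cdot2^i\},\qquad i=0,1,2,\dots$$
The $i$th set has at most $7\cdot2^i$ elements, each at least $4^i$. Therefore
$$\sum_{a\in A}a^{-7/10}\to0\qquad\text{as }a_0\to\infty. \tag{3.5}$$
If $2\cdot4^i\le k<8\cdot4^i$, divide $k-4^i$ by $2^i$ with remainder. This shows that every large integer $k$ can be written as
$$k=a+a',\qquad a,a'\in A,\qquad a,a'>k/8. \tag{3.6}$$

For $a\in A$ we use three lengths,
$$d_a=a^{-1/10},\qquad R_a=a^{-2},\qquad \delta_a=2^{-a^{9/10}}.$$
Go through the pairs $(a,\nu)\in A\times\{0,1\}$ in lexicographic order. At stage $(a,\nu)$, choose a maximal $d_a$-separated subset of
$$\{z\in\mathcal A_0:\ z\text{ is at distance at least }5R_a\text{ from all holes of earlier stages}\}. \tag{3.7}$$
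For each chosen point $p$, the open disc $B(p,\delta_a)$ is a *hole of generation $a$ and type $\nu$*. We write $a_p=a$ and $\delta_p=\delta_a$. For large $a_0$ the holes are disjoint, and each generation has at most $Ca^{1/5}$ of them. Let $K$ be the compact set obtained by removing all holes from $\mathcal A_0$.

Fix a smooth function $\phi$ that is positive on the open unit disc, vanishes elsewhere, and has integral $1$. Define
$$g_p(z)=2^{-a_p}\delta_p^{-2}\,\phi\Big(\frac{z-p}{\delta_p}\Big),\qquad g=\sum_pg_p,\qquad f=\frac14\sum_{p\text{ of type }1}g_p .$$
For each $N$, the $C^N$ norms of $f$ and $g$ are at most $C_N\sum_{a\ge a_0}a^{1/5}2^{-a+(N+2)a^{9/10}}$. Thus $f$ and $g$ are smooth and tend to $0$ in $C^\infty$ as $a_0\to\infty$. Also
$$fx+g\ge g/2\qquad\text{for }|x|\le2. \tag{3.8}$$

**Lemma 3.1.** *Let $p$ be the center of a hole of generation $a$ and type $\nu$, and let $B=B(p,R)$ with $R_a/2<R<R_a$. Then, uniformly as $a\to\infty$,*
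$$\int_Bg=2^{-a}\big(1+o(1)\big),\qquad \int_Bf=2^{-a}\big(\nu/4+o(1)\big).$$

**Proof:** The disc $B$ contains the hole at $p$. It meets no other hole of the same or an earlier stage. A hole of a later stage with generation $a'\le2a$ has its center at distance at least $5R_{a'}\ge\frac54R_a$ from $p$. Its radius is less than $R_a/4$, so it misses $B$ as well. The remaining holes contribute at most $C\sum_{a'>2a}(a')^{1/5}2^{-a'}=o(2^{-a})$. $\square$

### 3.3 Closing Up the Boundary

We now choose $\theta$ and $b$ so that (3.2) holds with these $f$ and $g$. Let $\theta-\sigma$ solve $\Delta(\theta-\sigma)=f$ in $\mathcal A$ with zero boundary values. Then $\theta\to\sigma$ in $C^\infty$ as $a_0\to\infty$.

With $\vartheta=\arg z$, we have $|z|^2P_\sigma=\partial_\sigma^2+(\partial_\vartheta+1)^2$. A Fourier mode $e^{im\vartheta}$ can contribute to the Dirichlet kernel only if $26(1+im)\in\pi\mathbb Z$, which never happens. By the Fredholm alternative, the Dirichlet problem for $P_\sigma$ is uniquely solvable in $C^{2,1/2}$. The same is then true for $P_\theta$ when $a_0$ is large. Let $b$ solve $P_\theta b=g$ with zero boundary values. By elliptic regularity, $b$ is smooth and tends to $0$ in $C^\infty$ as $a_0\to\infty$.

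Fix constants $c_0,C_0>0$, independent of large $a_0$, with $\mathcal HS(V)\ge c_0|V|^2$ and $|\theta_z|\le C_0$ on $\{S\le4\}$. Put $C_1=2C_0^2/c_0$. For $s>1$ let $\chi'(s)$ be a positive constant times $\exp\big(C_1s-1/(s-1)\big)$, with the constant so large that $\chi(4)>3$. Then $\chi''\ge C_1\chi'$.

**Lemma 3.2.** *For large $a_0$, the set $\Omega$ in (2.2) is a smooth bounded pseudoconvex domain. Its weakly pseudoconvex boundary points satisfy $S\le1$ and $z\in K$.*

**Proof:** First take $\theta=\sigma$ and $b=0$, and put $w'=e^{-i\sigma}w$. Then $\rho=-\operatorname{Im}w'+\chi(\sigma^2/36+|w'|^2)$. This is a convex function of $(\sigma,w')$ that takes negative values and is positive where $S=4$. So $0$ is a regular value, and $\Omega$ is diffeomorphic to the product of a convex body and a circle. These properties persist under $C^1$-small changes of $\rho$.

At boundary points with $S\le1$, the Levi form is $\ell$ by (3.1). By (3.8), it is nonnegative, and it vanishes only if $z\in K$.

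At a boundary point with $S>1$ we have $y=\chi(S)>0$ and $|x|<2$. A complex tangent vector $V$ satisfies $\partial r(V)=-\chi'\,\partial S(V)$. By (3.1),
$$\mathcal H\rho(V)\ge-2C_0\chi'\,|V|\,|\partial S(V)|+c_0\chi'|V|^2+\chi''|\partial S(V)|^2\ge\tfrac12c_0\chi'|V|^2>0 .\qquad\square$$

## 4. Properties of the Effective Hamiltonian

The following notation is used in this section.

1. The operators $D_j=X_j+\alpha_j/2$ are formally skew-adjoint. The effective Hamiltonian is $-\Lambda_{1/2}=-D_1^2-D_2^2$.
2. We regard $v(z,x)$ as a function of $z$ with values in the Schwartz space of $\mathbb R_x$, and assume it is smooth and compactly supported in $z\in\mathcal A$. We write $\|\cdot\|_x$ for the norm of $L^2(\mathbb R_x)$, and set
$$h(z)=\|v(z)\|_x,\qquad G(z)=\big(\|D_1v(z)\|_x^2+\|D_2v(z)\|_x^2\big)^{1/2}.$$
3. We say that $v$ lies in *band $k$* if its Fourier transform in $x$ is supported in $2^{k-1}\le|\xi|\le2^{k+1}$.

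Regard $\alpha$ and $\beta$ as $1$-forms. Solving $dx=\alpha x+\beta$ along a path $\omega$ in $\mathcal A$ gives an affine map $\Phi_\omega(x)=\lambda_\omega x+\tau_\omega$. The formula $U_\omega v=\lambda_\omega^{-1/2}\,v\circ\Phi_\omega^{-1}$ defines a unitary operator on $L^2(\mathbb R_x)$, which is parallel transport for $D_1,D_2$. Differentiating along the path gives
$$\|v(\omega(1))-U_\omega v(\omega(0))\|_x\le\int_\omega G\,|dz|. \tag{4.1}$$
In particular, $h$ is Lipschitz and $|\nabla h|\le G$ almost everywhere.

A *lasso* at $z$ around a disc $B$ follows a segment from $z$ to a point of $\partial B$, goes once around $\partial B$ counterclockwise, and returns along the segment. The next lemma is proved in the Appendix.

**Lemma 4.1.** *If a lasso $\omega$ around $B$ lies in a disc of radius $3d$ contained in $\mathcal A$, then, as $d\to0$,*
$$\log\lambda_\omega=-\int_Bf,\qquad \tau_\omega=-\big(1+O(d)\big)\int_Bg .$$

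So a hole of type $1$ gives a dilation, and a hole of type $0$ essentially gives a translation. The commutator of the two is a translation whose size is the product of the two sizes. This is how the sparse set $A$ can act on every band.

Let $\mathcal G_k$ be the set of points of $\mathcal A_0$ at distance at least $320k^{-2}$ from all holes of generation at most $k$.

**Lemma 4.2.** *If $k$ is large and $v$ lies in band $k$, then*
$$\int_{\mathcal G_k}h^2\le Ck^{-1/5}\log k\int_{\mathcal A}G^2 .$$

**Proof:** Write $k=a+a'$ as in (3.6), and put $d=k^{-1/10}$. Each point of $\mathcal G_k$ belongs to the set (3.7) at both stages $(a,1)$ and $(a',0)$. By maximality, it lies within $2d$ of a center $p_1$ of the first stage and a center $p_0$ of the second.

Cover $\mathcal G_k$ by the discs of radius $3d$ about a maximal $d$-separated subset. These discs have bounded overlap. Each such disc $B_*$ contains discs $B(p_1,R_a)$ and $B(p_0,R_{a'})$ as above. It suffices to prove the estimate on $B_*$.

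Take $z\in B_*$. Let $\omega_1$ and $\omega_0$ be lassos at $z$ around discs centered at $p_1$ and $p_0$, with radii as in Lemma 3.1. Use the subscripts $1$ and $0$ for their holonomies. Then $\Phi_1\Phi_0\Phi_1^{-1}\Phi_0^{-1}$ is exactly the translation by
$$\tau=(\lambda_1-1)\tau_0-(\lambda_0-1)\tau_1 .$$
Lemmas 3.1 and 4.1 give
$$\lambda_1-1=-2^{-a-2}(1+o(1)),\quad \tau_0=-2^{-a'}(1+o(1)),\quad \lambda_0-1=o(2^{-a'}),\quad \tau_1=O(2^{-a}).$$
Thus $\tau=2^{-k-2}(1+o(1))$, and $|e^{i\tau\xi}-1|\ge1/10$ throughout band $k$. By Plancherel's theorem, unitarity and (4.1),
$$\frac{h(z)}{10}\le\big\|(U_1U_0U_1^{-1}U_0^{-1}-1)v(z)\big\|_x\le2\int_{\omega_1}G\,|dz|+2\int_{\omega_0}G\,|dz| . \tag{4.2}$$

We now average. The lasso $\omega_1$ is determined by $z$ and by the end $z'$ of its segment, where $R_a/2<|z'-p_1|<R_a$. Average over $z\in B_*$ and over $z'$ in this annulus.

By polar coordinates about $p_1$ and the Schwarz inequality, the circle contributes at most $C\|G\|_{L^2(B_*)}$. By polar coordinates about $z'$, the average over $z$ of the integral along the segment is at most $C\int_{B_*}G(\zeta)|\zeta-z'|^{-1}$. The average of $|\zeta-z'|^{-1}$ over $z'$ is at most $C(|\zeta-p_1|+R_a)^{-1}$. Since $R_a\ge k^{-2}$, this function of $\zeta$ has $L^2(B_*)$ norm at most $C\sqrt{\log k}$.

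The same bounds hold for $\omega_0$. So (4.2) shows that the mean of $h$ on $B_*$ is at most $C\sqrt{\log k}\,\|G\|_{L^2(B_*)}$. The Poincaré inequality and $|\nabla h|\le G$ now give $\int_{B_*}h^2\le Cd^2\log k\int_{B_*}G^2$. $\square$

**Proposition 4.3.** *For every $\varepsilon>0$ there are an open set $O\supset K$ and an integer $k_0$ such that, for $v$ in any band $k\ge k_0$,*
$$\int_Oh^2\le\varepsilon\int_{\mathcal A}(G^2+h^2).$$

**Proof:** The set $K\setminus\mathcal G_k$ is covered by at most $Ck^{6/5}$ annuli of width $320k^{-2}$, so its area tends to $0$. Choose $O$ so that $O\setminus K$ has small area. Then $O\setminus\mathcal G_k$ has small area for all large $k$. By the Sobolev inequality,
$$\int_{O\setminus\mathcal G_k}h^2\le|O\setminus\mathcal G_k|^{1/2}\|h\|_{L^4}^2\le C|O\setminus\mathcal G_k|^{1/2}\int_{\mathcal A}(G^2+h^2).$$
Add the estimate of Lemma 4.2. $\square$

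We next connect the effective Hamiltonian with $Q$. Where $S<1$, the domain is the half-space $y>0$.

**Lemma 4.4.** *Fix $\zeta\in C_0^\infty(\{S<1\})$. For $u=u_1\,d\bar z+u_2\,d\bar w\in\mathcal D$, put $v=\zeta u_1$. Then, with norms taken over $y>0$,*
$$\|\zeta(u_2-cu_1)\|_{W^1}^2+\|D_1v\|^2+\|D_2v\|^2+\|(\partial_x+i\partial_y)v\|^2\le CQ(u).$$

**Proof:** The boundary condition reads $u_2=cu_1$ at $y=0$. By (F1), (F2) and (3.1), $Q(u)$ controls $\|u\|^2$, all antiholomorphic derivatives of $u$, and $\int_{y=0}\ell|v|^2$. By (3.3), it controls $(\partial_x+i\partial_y)v$.

For functions that vanish on the boundary, the antiholomorphic derivatives control the full gradient. Applied to $\zeta(u_2-cu_1)$, this bounds the first term. Applied to $yv$, it bounds $y\partial_xv$. Since $\bar Lv$ is controlled, (3.3) then gives $\|(D_1+iD_2)v\|^2\le CQ(u)$.

We have $[D_1,D_2]=-4\ell\,\partial_x-f/2$. Integration by parts yields
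$$\|D_1v\|^2+\|D_2v\|^2\le\|(D_1+iD_2)v\|^2+4\,\big|\operatorname{Re}\langle i\ell\,\partial_xv,v\rangle\big| .$$
Finally, $i\partial_x=i(\partial_x+i\partial_y)+\partial_y$. Since $\ell$ is independent of $y$, we have $\operatorname{Re}\langle\ell\,\partial_yv,v\rangle=-\frac12\int_{y=0}\ell|v|^2$. So the last term is at most $CQ(u)$. $\square$

**Theorem 4.5.** *The operator $N_1$ of $\Omega$ is compact.*

**Proof:** Let $\mu$ be the defect measure of a sequence $u^{(m)}$. By Lemma 3.2, it is carried by $\{S\le1,\ z\in K\}$.

We first show that $\mu=0$ on $\{S<1\}$. Fix $\zeta$ as in Lemma 4.4, and let $v_m=\zeta u^{(m)}_1$. By that lemma and Rellich's theorem, $\zeta(u_2^{(m)}-cu_1^{(m)})\to0$ in $L^2$. It remains to show that $v_m\to0$.

Choose smooth real Fourier multipliers $\Pi_k=\pi_k(\xi)$ in $x$, for $k\ge0$, with $\sum\pi_k^2=1$ and $\sum|\xi\pi_k'|^2\le C$. We take $\pi_0$ supported in $|\xi|\le2$, and $\pi_k$ supported in band $k$ for $k\ge1$. Up to sign, $[D_j,\Pi_k]$ is $\alpha_j$ times the multiplier $\xi\pi_k'$. Hence
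$$\sum_k\big(\|D_1\Pi_kv_m\|^2+\|D_2\Pi_kv_m\|^2+\|\Pi_kv_m\|^2\big)\le C. \tag{4.3}$$

Fix $k$. The $v_m$ have a common compact support, so $x\Pi_kv_m$, $\partial_x\Pi_kv_m$ and $x\partial_x\Pi_kv_m$ are bounded in $L^2$. By (4.3) and Lemma 4.4, the $s_1$, $s_2$ and $y$ derivatives of $\Pi_kv_m$ are bounded as well. Since $\Pi_kv_m\to0$ weakly, Rellich's theorem gives $\|\Pi_kv_m\|\to0$.

Given $\varepsilon>0$, take $O$ and $k_0$ from Proposition 4.3. The integral of $|v_m|^2$ over $\{z\notin O\}$ tends to $0$, because this closed set has $\mu$-measure zero. Apply the proposition for each $y$, and use (4.3):
$$\int_{z\in O}|v_m|^2=\sum_k\int_{z\in O}|\Pi_kv_m|^2\le\sum_{k<k_0}\|\Pi_kv_m\|^2+C\varepsilon .$$
Thus $v_m\to0$, and $\mu$ is carried by $\{S=1\}$.

Now let $M$ be large. Let $0\le\zeta\le1$ be a cutoff that equals $1$ near $\{S=1\}$ and is supported in $\{|S-1|<1/M\}$. Apply (F2) to $\zeta u^{(m)}$, with a nonpositive $\varphi$ that equals $M(S-1)-1$ on this shell. We obtain
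$$e^{-2}c_0M\|\zeta u^{(m)}\|^2\le Q(\zeta u^{(m)})\le2+C\int|\nabla\zeta|^2|u^{(m)}|^2 .$$
The last integral tends to $\int|\nabla\zeta|^2d\mu=0$. So $\mu$ has mass at most $2e^2/(c_0M)$ for every $M$, and $\mu=0$. $\square$

## 5. The Barrier Functions

The holes act strongly on high frequencies, but their total capacity is small. We now use this to show that the winding of the worm still obstructs Stein neighborhoods. At distance $t$ outside the domain, only the holes of generation $O(\log(1/t))$ matter, and their radii are much larger than $t$.

**Lemma 5.1.** *Let $a_0$ be large. There are a compact set $E\subset\{|\sigma|\le4\pi/3,\ |x|\le1/2\}$, constants $c_1,t_0>0$, and smooth functions $\psi_t(z,x)$ on $\{|\sigma|<5\}\times\mathbb R$, depending continuously on $t\in(0,t_0]$, with the following properties.*

- *(a) $\psi_t\le3/2$. The set $\{\psi_t>0\}$ lies in the interior of $E$ and has measure at least $c_1$.*
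- *(b) $\Lambda_{-1}\psi_t\ge c_1$ on $E$.*
- *(c) $\psi_t<0$ over every hole of generation at most $3\log_2(1/t)$, and $0\le\ell\le t^2$ on $\{\psi_t>0\}$.*
- *(d) $\|\psi_t\|_{C^2(E)}\le t^{-1/10}$.*

**Proof:** Put
$$q(x)=\sqrt{x^2+10^{-4}},\qquad \varphi(\sigma)=\tfrac12+\cos(\sigma/2),\qquad \Psi=\varphi(\sigma)-3q(x).$$
Let $E=\{|\sigma|<5,\ \Psi\ge0\}$. It is compact and lies in the stated set.

When $\theta=\sigma$ and $b=0$, the operator $\Lambda_{-1}$ acts on functions of $(\sigma,x)$ as $|z|^{-2}\big(\partial_\sigma^2+(x\partial_x-1)^2\big)$. We compute
$$\varphi''+\varphi=\tfrac34\varphi+\tfrac18,\qquad (x\partial_x-1)^2q=\frac{10^{-4}}q\Big(1+\frac{x^2}{q^2}\Big)\le\frac1{50}.$$
Since $\varphi\ge0$ on $E$, this gives $|z|^2\Lambda_{-1}\Psi\ge\frac18-\frac3{50}>0$ there. Hence $\Lambda_{-1}\Psi\ge2c_1$ on $E$ for the actual $\theta$ and $b$, with $c_1>0$ independent of large $a_0$.

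Let $R=2+\operatorname{diam}\mathcal A_0$. For each hole, define on $\mathcal A_0$
$$\varrho_p=(|z-p|^2+\delta_p^2)^{1/2},\qquad e_p=\log(R/\varrho_p)+C_2(R-\varrho_p)\ge0 .$$
We have $\Delta\log\varrho_p\ge0$, $\Delta\varrho_p\ge1/\varrho_p$ and $|\nabla\varrho_p|\le1$. On functions of $z$ alone, $\Lambda_{-1}=\Delta-2\alpha\cdot\nabla+|\alpha|^2$. Therefore
$$\Lambda_{-1}e_p\le-\frac{C_2}{\varrho_p}+2|\alpha|\Big(\frac1{\varrho_p}+C_2\Big)+|\alpha|^2\Big(\frac R{\varrho_p}+C_2R\Big)\le C_3,$$
provided $C_2\ge\sup(2|\alpha|+R|\alpha|^2)$. The constants $C_2$ and $C_3$ can be chosen independent of $p$ and of large $a_0$.

Set $m_p=2/\log(1/\delta_p)$, so that $m_pe_p\ge2$ on the hole at $p$. By (3.5),
$$\sum_pm_p\le C\sum_{a\in A}a^{1/5-9/10}\to0\qquad\text{as }a_0\to\infty. \tag{5.1}$$
Let $\kappa:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Define the finite sum
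$$\psi_t=\Psi-\sum_p\kappa\Big(\frac{a_p}{\log_2(1/t)}\Big)\,m_pe_p .$$

Property (b) follows from (5.1). We have $\psi_t\le\Psi\le3/2$, and $\Psi\ge1$ on a fixed open set. The $L^1$ norm of $\sum m_pe_p$ is small by (5.1). This gives (a), after decreasing $c_1$.

The first part of (c) holds by the choice of $m_p$. Over a hole of generation $a>3\log_2(1/t)$ we have $\ell\le C2^{-a+2a^{9/10}}\le t^2$ on $E$, if $t$ is small. Off the holes, $\ell=0$.

Finally, every hole in the sum has $a_p\le4\log_2(1/t)$, so $\delta_p^{-2}\le t^{-1/20}$ for small $t$. Since $\|e_p\|_{C^2}\le C\delta_p^{-2}$, we obtain (d). $\square$

We now fix $a_0$. Since $b$ is small, $S<1$ on $E\times\{y=0\}$. So this set lies in $b\Omega$, and $\Omega=\{y>0\}$ near it.

**Lemma 5.2.** *Decrease $t_0$ if necessary, and let $0<t\le t_0$ and $\tilde r=r-t\psi_t$. At each point of $\{\tilde r=0\}$ with $\psi_t>0$, the form $\mathcal H\tilde r$ is negative on the complex tangent line.*

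**Proof:** Write $\psi=\psi_t$. At such a point $y=-t\psi$. The complex tangent line is spanned by $\tilde L=L+V_2\partial_w$, where by (d)
$$r_wV_2=\frac{t\,r_w\,L\psi}{r_w-t\psi_w}=tL\psi+O(t^{9/5}).$$
By (3.1), (3.3), (c) and (d),
$$\mathcal Hr(\tilde L)=-t|\theta_z|^2\psi+2t\operatorname{Re}(i\theta_z\bar L\psi)+O(t^{9/5})=-\frac t4|\alpha|^2\psi+\frac t2\sum_j\alpha_jX_j\psi+O(t^{9/5}).$$
Similarly, (3.3) and (3.4) give $t\,\mathcal H\psi(\tilde L)=\frac t4\Lambda_0\psi+O(t^{9/5})$. Subtracting and using (b), we find
$$\mathcal H\tilde r(\tilde L)=-\frac t4\Lambda_{-1}\psi+O(t^{9/5})\le-\frac{c_1t}4+O(t^{9/5})<0.\qquad\square$$

**Theorem 5.3.** *There is a ball $V$, centered at a point of $b\Omega$, such that $F|_\Omega$ extends holomorphically to $\Omega\cup V$ for every $F$ holomorphic near $\overline\Omega$.*

**Proof:** For $m=(z,x)\in E$, let $d_F(m)$ be the supremum of those $d\in(0,1]$ for which $F$ continues analytically from $(m,0)$ along the segment $\{(m,y):-d<y\le0\}$. A continuation along a compact segment also serves for nearby segments. So $d_F$ is positive and lower semicontinuous. For the same reason, the continuations define a single-valued holomorphic function on
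$$\{(m,y):\ m\in\operatorname{int}E,\ -d_F(m)<y<0\},$$
which agrees with $F$ near $y=0$.

We claim that $d_F>t_0\psi_{t_0}$ on $E$. Suppose not. Since $d_F$ has a positive minimum and $\psi_t\le3/2$, there is a smallest $t\in(0,t_0]$ for which $d_F\le t\psi_t$ somewhere on $E$. By continuity in $t$, we have $d_F\ge t\psi_t$ on all of $E$, with equality at some point $m$.

Then $\psi_t(m)>0$, so $m$ is an interior point of $E$. Near $P=(m,-t\psi_t(m))$, the continuation of $F$ is holomorphic on the side $r-t\psi_t<0$. By Lemma 5.2 and (F6), it extends to a neighborhood of $P$. This contradicts the definition of $d_F(m)$ and proves the claim.

By (a), there is a point $m_0$ with $\psi_{t_0}(m_0)>0$. A sufficiently small ball $V$ about $(m_0,0)$ lies in $\{y>-t_0\psi_{t_0}\}$. It does not depend on $F$. $\square$

The identity $\Lambda_2^*=\Lambda_{-1}$ lets us use the same barriers for the index.

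**Proposition 5.4.** *The Diederich–Fornæss index of $\Omega$ is at most $2/3$.*

**Proof:** Otherwise, there is a smooth defining function $\tilde\rho$ for which $T=-\log(-\tilde\rho)$ satisfies
$$\mathcal HT\ge\tfrac23|\partial T|^2\qquad\text{in }\Omega. \tag{5.2}$$
Near $E\times\{y=0\}$, write $\tilde\rho=re^{h}$ with $h$ smooth, so that $T=-\log y-h$.

Let $(z,x)\in E$ with $z\in K$, so that $\ell=0$. For $\xi\in\mathbb C$ and small $y>0$, test (5.2) on $W=L+(y\xi/r_w)\partial_w$. By (3.1), $\mathcal H(-\log y)(W)=|\xi+i\theta_z|^2$. Letting $y\to0$ and using (3.4), we obtain
$$|\xi+i\theta_z|^2-\tfrac14\Lambda_0h\ge\tfrac23|\xi-Lh|^2 .$$
Choose $\xi+i\theta_z=-2(Lh+i\theta_z)$. This gives
$$\Lambda_0h+2\sum_j(X_jh+\alpha_j)^2\le0 . \tag{5.3}$$
Equivalently, the function $\varphi=e^{2h}|_{y=0}$ satisfies $\Lambda_2\varphi\le0$ at the points of $E$ over $K$.

Let $\Theta$ be a smooth convex function that vanishes on $(-\infty,0]$. Then $\Theta(\psi_t)$ is supported in $E$, and
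$$\Lambda_{-1}\Theta(\psi_t)\ge\Theta'(\psi_t)\Lambda_{-1}\psi_t+|\alpha|^2\big(\Theta(\psi_t)-\psi_t\Theta'(\psi_t)\big).$$
Multiply by $\varphi$ and integrate by parts. Then let $\Theta(s)$ approach $s_+=\max(s,0)$ uniformly, with $0\le\Theta'\le1$. By (a) and (b),
$$\int(\psi_t)_+\,\Lambda_2\varphi\ \ge\ c_1\int_{\psi_t>0}\varphi\ \ge\ c_1^2\min_E\varphi>0 .$$
By (c), the integrand on the left can be positive only over holes of generation greater than $3\log_2(1/t)$. It is uniformly bounded, and the area of these holes tends to $0$ with $t$. This is a contradiction. $\square$

## 6. The Passage to Higher Dimensions

In higher dimensions, a flat transverse direction can produce compactness even when the boundary contains discs. The first example with a disc is that of [21]. We need a version in which an arbitrary slice is prescribed.

**Proposition 6.1.** *Let $\Omega_0\subset\mathbb C^n$ be a smooth bounded pseudoconvex domain. There is a smooth bounded pseudoconvex domain $\Omega'\subset\Omega_0\times\mathbb C$ with compact $N_1$ such that $\Omega'\cap\{w=0\}=\Omega_0$. The hyperplane $w=0$ is transverse to $b\Omega'$.*

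**Proof:** By (F4), there are $\eta>0$ and a defining function $\rho$ of $\Omega_0$ such that $T=-\log(-\rho)$ satisfies $\mathcal HT\ge\eta|\partial T|^2$. After multiplying $\rho$ by a small constant, we may assume that $T$ is as large as we like on $\Omega_0$.

Put $m=1+|z|^2$ and $\psi=m\log T$. Then
$$\mathcal H\psi(V)\ge\log T\,|V|^2-\frac{C|V|\,|\partial T(V)|}T+\frac{\eta|\partial T(V)|^2}{2T}\ge\frac{\log T}2|V|^2+\frac{\eta|\partial T(V)|^2}{4T}.$$
Consequently
$$|V|^2\le\frac{2\,\mathcal H\psi(V)}{\log T},\qquad |\partial\psi(V)|^2\le C\log T\ \mathcal H\psi(V). \tag{6.1}$$

Let $R(z)=e^{-\psi/2}$, so that $R^2\le1/T$. Define
$$\Omega'=\{z\in\Omega_0,\ |w|<R(z)\}=\big\{\rho(z)+\exp\big(-|w|^{-2/m(z)}\big)<0\big\}.$$
The second expression gives a smooth defining function. Its $z$-differential is nonzero at boundary points with $w=0$, and its $w$-differential is nonzero at the others. Since $\psi$ is strictly plurisubharmonic, $\Omega'$ is pseudoconvex, and strictly so where $w\ne0$.

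Write $u=(u',u'')\in\mathcal D$, where $u''$ is the $w$-component. Where $w\neq0$, use the defining function $\log|w|^2+\psi$. The boundary condition is $u''=-w\,\partial\psi(u')$, and (F1) gives
$$Q(u)\ge\int_{\Omega_0}\Big(\int_{|w|<R}|\partial_{\bar w}u|^2+\frac{R^2}2\int_0^{2\pi}\mathcal H\psi\big(u'(z,Re^{i\vartheta})\big)\,d\vartheta\Big)\,dV(z).$$
By (6.1), on the circle $|w|=R$ we have $|u|^2\le C\,\mathcal H\psi(u')/\log T$. The Cauchy–Pompeiu formula and scaling give
$$\int_{|w|<R}|u|^2\le CR^2\Big(\int_{|w|<R}|\partial_{\bar w}u|^2+\int_0^{2\pi}|u(z,Re^{i\vartheta})|^2\,d\vartheta\Big).$$
Therefore $\int_{\{T>\tau\}}|u|^2\le CQ(u)/\log\tau$ for all large $\tau$. Every defect measure is carried by $b\Omega_0\times\{0\}$, so this estimate shows that it vanishes. $\square$

## 7. Proof of the Main Theorem

First let $n=2$, and let $\Omega$ be the domain of Section 3. Assertion 1 follows from Theorem 4.5 and (F3). Assertion 4 is Proposition 5.4, and the extension statement is Theorem 5.3. We take the ball $V$ so small that $V\cap\Omega$ is connected.

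Let $U$ be a pseudoconvex open set containing $\overline\Omega$. We may assume that $U$ is connected, so it is a domain of holomorphy. Every function holomorphic on $U$ agrees on $V\cap\Omega$ with a function holomorphic on $V$. Hence $V\subset U$. Since $V$ contains points outside $\overline\Omega$, assertion 2 follows.

Next let $F$ be holomorphic near $\overline\Omega$, and let $|\lambda|>\sup_{\overline\Omega}|F|$. Then $1/(F-\lambda)$ also extends to $V$, so the extension of $F$ omits the value $\lambda$. Thus $\sup_V|F|\le\sup_{\overline\Omega}|F|$. It follows that every uniform limit on $\overline\Omega$ of such functions extends holomorphically to $V$. The function in (F5) does not, which proves assertion 3.

For $n\ge3$, apply Proposition 6.1 successively $n-2$ times, starting from $\Omega$. The resulting domain $\Omega'$ has compact $N_1$, and so satisfies assertion 1. The other assertions follow by restriction to the slice $\mathbb C^2\times\{0\}$:

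- A pseudoconvex neighborhood of $\overline{\Omega'}$ meets the slice in a pseudoconvex neighborhood of $\overline\Omega$, so it contains $V\times\{0\}$. This set is not contained in $\overline{\Omega'}$, because $\overline{\Omega'}\subset\overline\Omega\times\mathbb C^{n-2}$.
- The function from assertion 3 for $\Omega$, regarded as independent of the new variables, cannot be approximated on $\overline{\Omega'}$.
- By transversality, a defining function of $\Omega'$ restricts to one of $\Omega$. So the index of $\Omega'$ is at most that of $\Omega$. $\square$

## Appendix

We prove Lemma 4.1. By the last identity in (3.3),
$$d\alpha=-f\,ds_1\wedge ds_2,\qquad d\beta+\beta\wedge\alpha=-g\,ds_1\wedge ds_2 .$$
Since $\log\lambda_\omega=\int_\omega\alpha$, the first formula of the lemma is Stokes' theorem.

For the second, let $\Gamma(u,\cdot)$, $0\le u\le1$, be the lasso with the same segment as $\omega$, but with $B$ shrunk by the factor $u$ toward the end of the segment. Let $v\in[0,1]$ be the parameter along each lasso. Let $x(u,v)$ solve
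$$x_v=\alpha(\Gamma_v)\,x+\beta(\Gamma_v),\qquad x(u,0)=0,$$
and put $e=x_u-\alpha(\Gamma_u)\,x-\beta(\Gamma_u)$. Differentiation gives
$$e_v=\alpha(\Gamma_v)\,e-(fx+g)\det(\Gamma_u,\Gamma_v).$$
Since $\Gamma_u=0$ along the segment, we have $e(u,0)=0$ and $e(u,1)=x_u(u,1)$. Also $x(0,1)=0$ and $x(1,1)=\tau_\omega$.

The circles sweep out $B$ once, with positive orientation. Solving the linear equation for $e$ and integrating in $u$, we therefore obtain
$$\tau_\omega=-\int_BJ\,(fx+g),$$
where $J$ is the exponential of the integral of $\alpha$ over part of a lasso. All the lassos have length $O(d)$, so $J=1+O(d)$ and $x=O(d)$. Since $0\le f\le g/4$, it follows that $\tau_\omega=-(1+O(d))\int_Bg$. $\square$
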